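\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\QC}{\mathrm{QC}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[THE SPLITTING PROBLEM FOR QUASICONFORMAL EXTENSION]{THE SPLITTING PROBLEM FOR QUASICONFORMAL EXTENSION AND THE REALISATION OF QUASI-ISOMETRY GROUPS OF SYMMETRIC SPACES}
\author{Claude}
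\date{Autonomous unpublished manuscript}

\begin{abstract}
Every quasiconformal homeomorphism of the sphere $\Sp^n$ extends to one of the ball $\Ba^{n+1}$. We study whether the extensions can be chosen compatibly with composition, that is, whether the sequence
$$1\to \QC(\Ba^{n+1},\partial)\to \QC(\Ba^{n+1})\to \QC(\Sp^n)\to 1$$
splits. For $n=1$ this is Sullivan's dream problem, which Epstein--Markovic answered in the negative.

We show that for every $n\geq 2$ the sequence does not split, even over a finitely generated subgroup, and even if the extensions are only required to be homeomorphisms that are hyperbolic quasi-isometries. More generally, we determine the symmetric spaces $X$ of non-positive curvature whose quasi-isometry group is realised by a group of homeomorphisms of $X$. They are exactly those with no Euclidean factor, no real hyperbolic factor of dimension at least $3$, and no complex hyperbolic factor of complex dimension at least $2$.
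\end{abstract}
\maketitle

\section{Introduction}

The extension of quasiconformal maps from a sphere to the ball that it bounds was first studied by Beurling--Ahlfors in 1956 in \cite{BA}, in the case of the circle. Let $n\geq 1$. We denote by $\QC(\Ba^{n+1})$ the group of quasiconformal homeomorphisms of the open unit ball of $\R^{n+1}$, and by $\QC(\Sp^n)$ that of the sphere, where for $n=1$ quasiconformal means quasisymmetric. Taking boundary values defines a homomorphism from the first group to the second. Its surjectivity was proved for $n=1$ in \cite{BA}, for $n=2$ by Ahlfors \cite{Ahl}, for $n=3$ by Carleson \cite{Car}, and for all $n$ by Tukia--V\"ais\"al\"a \cite{TV}. Writing $\QC(\Ba^{n+1},\partial)$ for the kernel, we obtain the short exact sequence:
\begin{equation}\label{ses}
1\longrightarrow \QC(\Ba^{n+1},\partial)\longrightarrow \QC(\Ba^{n+1})\longrightarrow \QC(\Sp^n)\longrightarrow 1.
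\end{equation}
A section of \eqref{ses} would extend all quasiconformal group actions on the sphere to the ball at once. For $n=1$, the question of its existence goes back to Sullivan and is known as the dream problem. Epstein--Markovic proved in \cite{EM} that there is no section in this case. The answer depends on the regularity: for homeomorphisms, or bi-Lipschitz homeomorphisms, coning provides a section, while for smooth diffeomorphisms Ghys showed in \cite{Ghy} that there is none. Extension problems for homeomorphism and diffeomorphism groups of other manifolds were solved by Chen--Mann in \cite{CM}. We know of no earlier solution of the splitting problem of \eqref{ses} for $n\geq 2$.

The problem has a large-scale version. For a metric space $X$, let $\QI(X)$ be the group of quasi-isometries of $X$, two of them being identified when they are at bounded distance from each other. A \emph{realisation} of a subgroup $\Gamma$ of $\QI(X)$ is a homomorphism
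$$s:\Gamma\longrightarrow \mathrm{Homeo}(X)$$
such that $s(\gamma)$ is a quasi-isometry in the class $\gamma$, for every $\gamma\in\Gamma$. No continuity of $s$ and no uniformity of the constants is required. For the real hyperbolic space we have $\QI(\Hy^{n+1}_\R)\cong\QC(\Sp^n)$, and the elements of $\QC(\Ba^{n+1})$ are quasi-isometries of the hyperbolic metric [\cite{GO}, Theorem 3]. Hence a section of \eqref{ses} is a realisation. For $n=1$ a realisation is strictly less than a section: Ibragimov showed in \cite{Ibr} that the quasisymmetric maps of the real line do extend, compatibly with composition, to quasi-isometries of the half-plane. Thus the theorem of Epstein--Markovic depends on the behaviour of quasiconformal maps at small scales. We will see that for $n\geq2$ there is already an obstruction at large scales.

Our first result settles the splitting problem in the remaining dimensions.

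\begin{theoremx}\label{thA}
Let $n\geq 2$. The short exact sequence \eqref{ses} does not split. More precisely, it admits no section over some finitely generated group of orientation-preserving quasiconformal homeomorphisms of $\Sp^n$.
\end{theoremx}
\noindent
It is deduced in Section \ref{S5} from the proof of the next statement. By a symmetric space we will always mean a simply connected Riemannian symmetric space of non-positive curvature. We denote by $\Hy^m_\C$ the complex hyperbolic space of complex dimension $m$.

\begin{theoremx}\label{thB}
Let $X=X_1\times X_2$ be a symmetric space, where $X_2$ may be a point, and where $X_1$ is $\R$, or $\Hy^m_\R$ with $m\geq 3$, or $\Hy^m_\C$ with $m\geq 2$. Then some finitely generated subgroup of $\QI(X)$ admits no realisation.
\end{theoremx}
\noindent
The proof has two ingredients. In Section \ref{S3} we construct four diffeomorphisms of $\R$ that satisfy four commutation relations outside a compact set, and we show that no bounded perturbation makes these relations hold everywhere. These diffeomorphisms act on hyperbolic space along a geodesic, as described in Section \ref{S2}. The second ingredient is torsion. A realisation of a finite group of isometries whose fixed point set is this geodesic has a fixed point set $F$ joining its two ends. Using the consequences of Smith theory given in Section \ref{S4}, we show that the compactly supported diffeomorphisms of $\R$ act on $F$ through an Abelian quotient, and therefore trivially. So the four relations would hold everywhere on $F$. Finite order elements were used for extension problems in \cite{Ghy} and \cite{EM}.

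In Section \ref{S6} we construct a realisation in all other cases, which gives the following classification.

\begin{theoremx}\label{thC}
Let $X$ be a symmetric space. Then:
\begin{itemize}
\item $\QI(X)$ admits a realisation if and only if $X$ has no factor $\R$, no factor $\Hy^m_\R$ with $m\geq3$, and no factor $\Hy^m_\C$ with $m\geq 2$.
\item If $X$ is irreducible and non-flat, $\QI(X)$ admits a realisation by bi-Lipschitz homeomorphisms if and only if $X$ is neither a real nor a complex hyperbolic space.
\end{itemize}
\end{theoremx}

\section{Some quasi-isometries of $\Hy^m_\R$ and $\Hy^m_\C$}\label{S2}

We compose maps from right to left, and we write $[x,y]=xyx^{-1}y^{-1}$. Rescaling the factors of a symmetric space does not affect any of our statements.

In this section $X_1$ is $\Hy^m_\R$ with $m\geq 3$ (the real case) or $\Hy^m_\C$ with $m\geq 2$ (the complex case), and $n=\dim_\R X_1-1$. Quasi-isometries of $X_1$ extend to the sphere at infinity, and this identifies $\QI(X_1)$ with the group of quasisymmetric homeomorphisms of that sphere for a visual metric, see \cite{Pau} and \cite{BS}. We will use this identification throughout.

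In the real case we use the half-space $X_1=\R^n\times(0,\infty)$, and we set $h(x)=\log|x|$, where $|x|$ is the Euclidean norm in $\R^{n+1}$. In the complex case we set $r=m-1$, and we use the Siegel domain
$$X_1=\{(z,w)\in\C^r\times\C\ |\ v>|z|^2\},\qquad w=u+iv,\quad z_k=x_k+iy_k,$$
with the metric
\begin{equation}\label{siegel}
\frac{|dz|^2}{v-|z|^2}+\frac{\big|\frac{1}{2i}dw-\bar z\cdot dz\big|^2}{(v-|z|^2)^2},
\end{equation}
and we set $h(z,w)=\log|w|$. The hypersurface $v=|z|^2$ has the coordinates $(z,u)\in\R^n$ and the contact form $\alpha=du+2\,\mathrm{Im}(\bar z\cdot dz)$.

In both cases the sphere at infinity is $\R^n\cup\{\infty\}$, and $h$ tends to $-\infty$ at $0$ and to $+\infty$ at $\infty$. The compactly supported diffeomorphisms of $\R^n$ in the real case, and the compactly supported contactomorphisms in the complex case, are bi-Lipschitz for a visual metric. So they belong to $\QI(X_1)$.

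We next define a finite $2$-group $K$ of isometries of $X_1$. In the real case, $K$ is the group of diagonal matrices of $SO(n)$. In the complex case, $K$ is generated by the commuting involutions $\iota_1,\dots,\iota_r$ and $\kappa$, where $\iota_k$ changes the sign of $z_k$ and $\kappa(z,w)=(\bar z,-\bar w)$. In both cases the fixed point set of $K$ is the geodesic from $0$ to $\infty$. In the real case this is where we need $n\geq2$.

We call a pair of coordinates \emph{admissible} if it is $(x_k,x_l)$ with $k\neq l$ in the real case, or $(x_k,y_k)$ in the complex case. Given an admissible pair, $SL_2(\R)$ acts linearly on these two coordinates of $\R^n$ and trivially on the others. These maps belong to $\QI(X_1)$. Indeed, $X_1$ is a group $N\rtimes\R$ with a left-invariant metric, where $N$ is $\R^n$ or the Heisenberg group, and they are induced by automorphisms of this group.

Finally, let $\D$ be the group of increasing smooth diffeomorphisms $f$ of $\R$ such that $\log f'$ and $f''$ are bounded, and let $\D_c$ be the subgroup of those with compact support.

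\begin{proposition}\label{radial}
The function $h$ is Lipschitz, and there is an action $f\mapsto R(f)$ of $\D$ on $X_1$ by bi-Lipschitz homeomorphisms that commutes with $K$ and satisfies $h\circ R(f)=f\circ h$. For $f\in\D_c$, the boundary map of $R(f)$ is the end of a smooth $K$-equivariant isotopy that starts at the identity and is supported in a compact subset of $\R^n\setminus\{0\}$. In the complex case this is a contact isotopy.
\end{proposition}

\begin{proof}
In the real case we write $x=e^t\omega$, with $\omega$ in the upper unit hemisphere. Then $h=t$, the metric is $(dt^2+|d\omega|^2)/\omega_{n+1}^2$, and we set $R(f)(t,\omega)=(f(t),\omega)$. The first sentence of the statement is clear.

In the complex case we write $w=e^{t+i\psi}$ with $0<\psi<\pi$, and we set
$$p=\cot\psi,\qquad z=\sqrt v\,e^{i\psi/2}\eta .$$
Then $(t,p,\eta)$, with $|\eta|<1$, are coordinates on $X_1$, and $h=t$. Let $\delta=1-|\eta|^2$, $\vartheta=i\,dw/(2v)$ and $\nabla\eta=d\eta+\frac i2\eta\,p\,dt$. From $du/v=p\,dt-d\psi$ we obtain:
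$$dz=\sqrt v\,e^{i\psi/2}(\nabla\eta-\eta\vartheta),\qquad \tfrac1{2i}dw-\bar z\cdot dz=-v(\delta\vartheta+\bar\eta\cdot\nabla\eta).$$
When we substitute in \eqref{siegel} the mixed terms cancel, and the metric becomes:
\begin{equation}\label{metric}
\frac{|\vartheta|^2+|\nabla\eta|^2}{\delta}+\frac{|\bar\eta\cdot\nabla\eta|^2}{\delta^2},\qquad\text{where}\quad 4|\vartheta|^2=(1+p^2)\,dt^2+\frac{dp^2}{1+p^2}.
\end{equation}
In particular, $h$ is Lipschitz. We define
$$R(f)(t,p,\eta)=\big(f(t),\,p/f'(t),\,\eta\big).$$
This is an action by the chain rule. It commutes with the $\iota_k$, and with $\kappa$, which is given by $(t,p,\eta)\mapsto(t,-p,-i\bar\eta)$. It preserves $\eta$ and $p\,dt$, and so $\nabla\eta$. Since $d(p/f')=dp/f'-pf''dt/f'^2$, the pull-back of $|\vartheta|^2$ is at most a constant times $|\vartheta|^2$. By \eqref{metric}, $R(f)$ is Lipschitz, and so is its inverse $R(f^{-1})$.

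To find the boundary map, let $\zeta=z/\sqrt w=\sqrt{\sin\psi}\,\eta$. Then $R(f)$ is given by
$$(t,\psi,\zeta)\longmapsto\Big(f(t),\ \arg q,\ \sqrt{f'(t)/|q|}\;\zeta\Big),\qquad q=\cos\psi+if'(t)\sin\psi,$$
and this formula is smooth on $\{v\geq|z|^2,\ w\neq0\}$. On the part of the boundary where $z\neq 0$ we have $\alpha/v=p\,dt+2\,\mathrm{Im}(\bar\eta\cdot d\eta)$, which is preserved. By continuity, $R(f)$ induces a contactomorphism of $\R^n\setminus\{0\}$.

In both cases, for $f\in\D_c$ the required isotopy is $R\big((1-\tau)\id+\tau f\big)$, $0\leq\tau\leq1$.
\end{proof}

We will need the classical fragmentation argument, see \cite{Ban}, in an equivariant form.

\begin{corollary}\label{frag}
Let $f\in\D_c$, and let $\mathcal U$ be a cover of $\R^n\setminus\{0\}$ by $K$-invariant open sets. In $\QI(X_1)$, $R(f)$ is a finite product of elements that commute with $K$, each of which is supported in a compact subset of a member of $\mathcal U$.
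\end{corollary}

\begin{proof}
Choose smooth $K$-invariant functions $\chi_1,\dots,\chi_l$, where $\chi_k$ has compact support in some $U_k\in\mathcal U$, whose sum is $1$ on the support of the isotopy of Proposition \ref{radial}. Let $H$ be the time-dependent vector field of this isotopy in the real case, and its contact Hamiltonian in the complex case. The flow generated by $(\chi_1+\dots+\chi_k)H$ commutes with $K$. In the complex case this holds because each element of $K$ multiplies $\alpha$ and $H$ by the same sign. Let $\Phi_k$ be the map given by this flow over a time interval, with $\Phi_0=\id$. If the interval is short enough, $\Phi_{k-1}^{-1}\Phi_k$ has compact support in $U_k$. The product of these maps is $\Phi_l$, so it suffices to cut $[0,1]$ into short intervals.
\end{proof}

\section{The realisation problem for the real line}\label{S3}

In this section we construct the four diffeomorphisms mentioned in the introduction, and we treat the case $X_1=\R$ of Theorem \ref{thB}. Related obstructions for actions on the line were found by Mann \cite{Man} for germs at infinity and by Ye--Zhao \cite{YZ} for $\QI(\R)$. We need one that applies to actions on an arbitrary set.

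Choose $c_0\in\D_c$, supported in $[1,4]$, such that $c_0(t)=2+(t-2)/2$ on $[2,3]$, and let $J=[8/3,3]$. For $k\geq1$, the interval $c_0^k(J)$ lies in $[2,5/2]$, and so it is disjoint from $J$. Choose $e_0,g_0\in\D_c$ that are supported in $J$ and do not commute, and choose $\lambda\geq4$ such that $\lambda c_0'\geq2$ everywhere. We define:
$$d(t)=\lambda t,\qquad c=\prod_{k\geq0}d^kc_0d^{-k},\qquad a=dc,\qquad e=\prod_{k\geq0}d^ke_0d^{-k},\qquad g=\prod_{k\geq0}a^kg_0a^{-k}.$$
In each product the $k^{th}$ factor is supported in $[\lambda^k,\lambda^{k+1}]$. For $g$, this follows from the fact that $c$ and $d$ commute on $[1,\infty)$, so that $a^k=d^kc_0^k$ on $J$. In particular, $a^k$ is affine on $J$, with slope $(\lambda/2)^k\geq1$. Hence $d,a,e,g\in\D$, and $a'\geq2$. For $k\geq1$ the intervals $d^k(J)$ and $a^k(J)$ are disjoint. Therefore the commutators
\begin{equation}\label{four}
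[d,a]=dc_0^{-1}d^{-1},\qquad [d,e]=e_0^{-1},\qquad [a,g]=g_0^{-1},\qquad [e,g]=[e_0,g_0]
\end{equation}
all belong to $\D_c$.

\begin{proposition}\label{line}
Let $Y$ be a set and let $h:Y\to\R$ be surjective. Let $D,A,E,G$ be bijections of $Y$ such that the functions
$$hD-dh,\qquad hA-ah,\qquad hE-eh,\qquad hG-gh$$
are bounded. Then the commutators $[D,A]$, $[D,E]$, $[A,G]$ and $[E,G]$ are not all trivial.
\end{proposition}

\begin{proof}
Suppose that they are. We first straighten $h$ by the limiting argument of Hyers \cite{Hye}. Consecutive terms of the sequence $\lambda^{-k}hD^k$ differ by $O(\lambda^{-k})$, so it converges to a function $\varphi$ such that $\varphi-h$ is bounded and $\varphi D=\lambda\varphi$. As $a,e,g$ are Lipschitz, the functions $\varphi A-a\varphi$, $\varphi E-e\varphi$ and $\varphi G-g\varphi$ are bounded. The image of $\varphi$ is dense, because $h(y)=\lambda^kt$ implies that $\varphi(D^{-k}y)=t+O(\lambda^{-k})$.

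Since $A$ commutes with $D$, for all $y\in Y$ and $k\geq0$ we have:
$$\varphi(Ay)=\lambda^{-k}\varphi(AD^ky)=\lambda^{-k}a\big(\lambda^k\varphi(y)\big)+O(\lambda^{-k}).$$
For each $t\in\R$ the sequence $\lambda^{-k}a(\lambda^kt)$ is eventually constant. Denoting its limit by $\tilde a(t)$, we obtain $\varphi A=\tilde a\varphi$. Note that $\tilde a=a$ on $[1,\infty)$, and that $|\tilde a(t)-\tilde a(t')|\geq2|t-t'|$ for all $t,t'$. The same computation for $E$ gives:
\begin{equation}\label{eqE}
\varphi(Ey)=e_0(\varphi(y)),\quad\text{whenever }\varphi(y)\in J.
\end{equation}
Now let $\varphi(y)\in J$. Since $G$ commutes with $A$, and $ga^k=a^kg_0$ on $J$, we have:
$$\tilde a^k\big(\varphi(Gy)\big)=\varphi(GA^ky)=g\big(a^k(\varphi(y))\big)+O(1)=\tilde a^k\big(g_0(\varphi(y))\big)+O(1),$$
where the error is bounded independently of $k$. As $\tilde a^k$ multiplies distances by at least $2^k$, it follows that:
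\begin{equation}\label{eqG}
\varphi(Gy)=g_0(\varphi(y)),\quad\text{whenever }\varphi(y)\in J.
\end{equation}
The maps $e_0$ and $g_0$ preserve $J$. From \eqref{eqE}, \eqref{eqG} and $EG=GE$, they commute on a dense subset of $J$, and hence everywhere. This contradicts their choice.
\end{proof}

\begin{corollary}\label{flat}
Theorem \ref{thB} holds for $X_1=\R$.
\end{corollary}

\begin{proof}
Let $\Gamma\subset\QI(\R\times X_2)$ be generated by the classes of $f\times\id$, for $f\in\{d,a,e,g\}$. The elements of $\D_c$ are at bounded distance from the identity, so the commutators \eqref{four} are trivial in $\Gamma$. A realisation of $\Gamma$ would contradict Proposition \ref{line}, with $Y=X$ and $h$ the projection to $\R$.
\end{proof}

\section{Fixed point sets of finite $2$-groups acting on a ball}\label{S4}

In this section $\widetilde H^*$ denotes reduced \v{C}ech cohomology with coefficients in $\Z_2$, and a non-empty space is acyclic if this cohomology vanishes. The actions that we consider need not be locally linear, and we only use the following form of Smith theory.

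\begin{theorem}[Smith, see {[\cite{Bre}, Chapter III, Section 7]}]\label{smith}
If a finite $2$-group acts by homeomorphisms on a Euclidean space or on a closed ball, then its fixed point set is acyclic. In particular, it is connected.
\end{theorem}

Let $B$ be the closed unit ball of a Euclidean space $V$, and let $P$ be a finite $2$-subgroup of $O(V)$. Suppose that we are given an action of $P$ on $B$ by homeomorphisms that agrees with the linear action on $\partial B$. For a subgroup $K$ of $P$, we denote by $V^K$ its fixed subspace for the linear action, by $S^K$ the unit sphere of $V^K$, and by $B^K$ its fixed point set for the given action. Thus $B^K\cap\partial B=S^K$.

\begin{proposition}\label{puncture}
Suppose that $V^K\neq0$, and let $y\in B^K\setminus S^K$. Then the restriction $\widetilde H^*(B^K\setminus\{y\})\to\widetilde H^*(S^K)$ is an isomorphism.
\end{proposition}

\begin{proof}
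We extend the action to the sphere $V\cup\{\infty\}$, using the linear action outside $B$. The fixed point set of $K$ is then $B^K\cup\Delta$, where $\Delta=\{x\in V^K\ |\ |x|\geq1\}\cup\{\infty\}$ is a closed disc that meets $B^K$ in $S^K$. The complement of $y$ in the sphere is $K$-invariant and homeomorphic to $V$. So $(B^K\setminus\{y\})\cup\Delta$ is acyclic by Theorem \ref{smith}. The result follows from the Mayer--Vietoris sequence of these two closed subsets.
\end{proof}

\begin{corollary}\label{dim1}
If $V^K=V^P$ is a line, then $B^K=B^P$.
\end{corollary}

\begin{proof}
By Proposition \ref{puncture} in degree $0$, every $y\in B^K\setminus S^K$ separates the two points of $S^K$ in $B^K$. The subset $B^P$ is connected and contains these two points, so it contains $y$.
\end{proof}

\begin{corollary}\label{dim2}
Let $K_0\subset K$ be subgroups of $P$ such that $\dim V^{K_0}=2$ and $\dim V^K=1$. Let $j$ be a homeomorphism of $B^{K_0}$ that preserves $B^K$ and interchanges the two arcs of $S^{K_0}\setminus S^K$. Then every fixed point of $j$ lies in $B^K$.
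\end{corollary}

\begin{proof}
Suppose that $j$ fixes a point $y\notin B^K$. Then $y$ does not belong to $\Theta=S^{K_0}\cup B^K$. By Proposition \ref{puncture}, $\widetilde H^1(B^{K_0}\setminus\{y\})$ has a unique non-zero element. Its restriction to $\Theta$ is a $j$-invariant class that is non-zero on the circle $S^{K_0}$.

On the other hand, $B^K$ is compact and acyclic, and $\Theta/B^K$ is a wedge of two circles. Hence $\widetilde H^1(\Theta)\cong\widetilde H^1(\Theta/B^K)\cong\Z_2\oplus\Z_2$. The map $j$ interchanges the two coordinates, and the restriction to $S^{K_0}$ is their sum. So every $j$-invariant class vanishes on $S^{K_0}$, which is a contradiction.
\end{proof}

\section{The splitting problem for $\Hy^m_\R$, $m\geq3$, and $\Hy^m_\C$, $m\geq2$}\label{S5}

In this section we prove Theorems \ref{thA} and \ref{thB}. Let $X=X_1\times X_2$, with $X_1$ as in Section \ref{S2}. We regard $\QI(X_1)$ as a subgroup of $\QI(X)$, acting trivially on $X_2$, and $h$ as a function on $X$. Let $\sigma$ be the geodesic symmetry of $X_2$ at a point $o_2$, acting trivially on $X_1$. It commutes with $\QI(X_1)$. The fixed point set of the finite $2$-group $\widehat K=K\times\langle\sigma\rangle$ is the geodesic from $0$ to $\infty$ in $X_1\times\{o_2\}$.

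Let $s$ be a realisation of a subgroup $\Gamma$ of $\QI(X)$ that contains $\widehat K$ and the other elements to which we apply $s$ below. None of these elements depends on $s$, and we will see that only finitely many of them are needed. We set:
$$F=\{x\in X\ |\ s(k)x=x\ \text{for all}\ k\in\widehat K\}.$$
If $\gamma\in\QI(X_1)$ commutes with $K$, then $s(\gamma)$ preserves $F$.

The exponential map at a point $o$ of the above geodesic identifies the visual compactification of $X$ with a closed ball $B$, on which the isometries fixing $o$ act linearly. If $P\subset\Gamma$ is a finite $2$-group of such isometries, then $s(k)$ is at bounded distance from $k$ for each $k\in P$, so it extends to a homeomorphism of $B$ that agrees with $k$ on $\partial B$. We are thus in the setting of Section \ref{S4}, and $B^{\widehat K}=F\cup\{0,\infty\}$.

If a sequence in $X$ converges to a point at infinity of $X_1\times\{o_2\}$, then so does its projection to $X_1$. Hence $h$ extends to a continuous map $B^{\widehat K}\to[-\infty,+\infty]$ that sends $0$ to $-\infty$ and $\infty$ to $+\infty$. Since $B^{\widehat K}$ is connected, we obtain:
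\begin{equation}\label{onto}
h(F)=\R.
\end{equation}

\begin{proposition}\label{squeeze}
Let $L=\mathrm{diag}(2,1/2)\in SL_2(\R)$ act on an admissible pair of coordinates. Then $s(L)$ fixes $F$ pointwise.
\end{proposition}

\begin{proof}
Let $\rho$ be the rotation by $\pi/2$ of this pair of coordinates. It is an isometry of order $4$ that fixes the geodesic from $0$ to $\infty$ pointwise. It normalises $K$: this is clear in the real case, and in the complex case $\rho$ commutes with $\iota_1,\dots,\iota_r$ and $\rho\kappa\rho^{-1}=\iota_k\kappa$, where $(x_k,y_k)$ is the given pair. So $P=\langle\widehat K,\rho\rangle$ is a finite $2$-group, and $s(\rho)$ fixes $F$ pointwise by Corollary \ref{dim1}. The element $M=\mathrm{diag}(\sqrt2,1/\sqrt2)$ commutes with $K$, so $s(M)$ preserves $F$. The result follows from $L=[M,\rho]$.
\end{proof}

\begin{proposition}\label{escape}
Every $\xi\in\R^n\setminus\{0\}$ has a $K$-invariant open neighbourhood $U$ for which there exists $\gamma\in\QI(X_1)$ such that $s(\gamma)$ fixes $F$ pointwise, and $\gamma^k\to\infty$ uniformly on $U$ as $k\to+\infty$. Both $U$ and $\gamma$ are independent of $s$.
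\end{proposition}

\begin{proof}
Suppose that $\xi$ has a non-zero coordinate that belongs to an admissible pair. Let $U$ be the set where the absolute value of this coordinate is more than half of its absolute value at $\xi$. By Proposition \ref{squeeze} we may take $\gamma=L$ or $\gamma=L^{-1}$. This covers the real case.

It remains to treat the points $\xi=(0,u)$, $u\neq0$, in the complex case. Their $K$-orbit is $\{\xi,\kappa\xi\}$. The maps that commute with $K$ preserve the axis $z=0$, and our aim is to find an element that moves $\xi$ off this axis and still preserves $F$. From now on $SL_2(\R)$ acts on $(x_1,y_1)$. We will \emph{localise} a contact isotopy as follows. We multiply its Hamiltonian by a bump function that is invariant under $\iota_1,\dots,\iota_r$, equal to $1$ near $\xi$, and supported in a small neighbourhood of $\xi$ disjoint from the hyperplane $u=0$. We then compose the resulting contactomorphism with its conjugate by $\kappa$, whose support is disjoint from its own. The product commutes with $\kappa$, and with every $\iota_k$ that commutes with the given isotopy.

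Since $L$ is not central, it normally generates $SL_2(\R)$. Thus we can write:
$$\iota_1=-I=\prod_{k=1}^{l}T_kL^{\varepsilon_k}T_k^{-1},\qquad T_k\in SL_2(\R),\quad\varepsilon_k=\pm1.$$
A smooth path from $I$ to $T_k$ in $SL_2(\R)$ is a contact isotopy that fixes $\xi$. Localising it, we obtain a contactomorphism $\beta_k$ that commutes with $K$ and agrees with $T_k$ near $\xi$. Let
$$j=\iota_1\prod_{k=1}^{l}\beta_kL^{\varepsilon_k}\beta_k^{-1}.$$
This element has the following properties:
\begin{enumerate}[label=(\roman*)]
\item It commutes with $K$, and it is the identity near $\xi$, and hence near $\kappa\xi$.
\item The homeomorphism $s(j)$ fixes $F$ pointwise, because $s(\iota_1)$ and $s(L)$ do, and each $s(\beta_k)$ preserves $F$.
\item It acts on the $x_1$-axis as multiplication by a negative number, because each $\beta_k$ fixes this axis pointwise.
\end{enumerate}

Let $K_0=\langle\kappa,\iota_2,\dots,\iota_r,\sigma\rangle$, and let $Q\subset X$ be the fixed point set of $s(K_0)$. The fixed point set of $K_0$ at infinity is the circle $C$ formed by the $x_1$-axis and $\infty$, so $B^{K_0}=Q\cup C$. By (i), $s(j)$ preserves $Q$. Its restriction to $Q$ extends to a homeomorphism of $Q\cup C$ that agrees with $j$ on $C$. Indeed, if a sequence $(q_k)$ in $Q$ converges to $\xi'\in C$, then the projections to $X_1$ of the points $s(j)q_k$ converge to $j(\xi')$. So $j(\xi')$ is the only accumulation point of $(s(j)q_k)$ in the compact set $Q\cup C$. By (ii), (iii) and Corollary \ref{dim2}, we obtain:
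\begin{equation}\label{newF}
F=\{x\in Q\ |\ s(j)x=x\}.
\end{equation}

Now consider the contact flow $(x_1,u)\mapsto(x_1+\tau,u-2\tau y_1)$, which leaves the other coordinates unchanged and commutes with $\iota_2,\dots,\iota_r$. Localising it for a short time, we obtain a contactomorphism $\mu$ that commutes with $K_0$, is supported in the set where $j$ is the identity, and sends $\xi$ and $\kappa\xi$ to points with $x_1\neq0$. Since $\mu$ commutes with $K_0$ and with $j$, it follows from \eqref{newF} that $s(\mu)$ preserves $F$. Let $\gamma=\mu^{-1}L\mu$. Then $s(\gamma)$ fixes $F$ pointwise. Let $U$ be a $K$-invariant open neighbourhood of $\{\xi,\kappa\xi\}$ such that $|x_1|$ has a positive lower bound on $\mu(U)$. As $\mu$ has compact support, $\gamma^k=\mu^{-1}L^k\mu$ tends to $\infty$ uniformly on $U$.
\end{proof}

\begin{proposition}\label{trivial}
For every $f\in\D_c$, the homeomorphism $s(R(f))$ fixes $F$ pointwise.
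\end{proposition}

\begin{proof}
By the theorem of Mather and Thurston, see \cite{Thu} and [\cite{Ban}, Chapter 2], the group $\D_c$ is perfect. So it suffices to show that for $f_1,f_2\in\D_c$ the restrictions to $F$ of $s(R(f_1))$ and $s(R(f_2))$ commute.

By Corollary \ref{frag}, $R(f_1)$ is a finite product of elements $\phi$ that commute with $K$, each of which is supported in a set $U$ given by Proposition \ref{escape}. Let $\gamma$ be the element associated with $U$. The support of $R(f_2)$ is a compact subset of $\R^n$, so for large $k$ it is disjoint from $\gamma^k(U)$. Hence $\gamma^k\phi\gamma^{-k}$ commutes with $R(f_2)$. The images of $\gamma$, $\phi$ and $R(f_2)$ under $s$ preserve $F$, and $s(\gamma)$ is the identity on $F$. Therefore $s(\phi)$ and $s(R(f_2))$ commute on $F$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Corollary \ref{flat}, we may suppose that $X_1\neq\R$. We apply Proposition \ref{trivial} only to the four commutators \eqref{four}. Each of them is a finite product of commutators in $\D_c$, each of these requires finitely many pairs $(\phi,\gamma)$, and each $\gamma$ requires finitely many elements $\rho$, $M$, $\beta_k$ and $\mu$. All of these choices are independent of $s$. Let $\Gamma$ be generated by the elements so chosen, by $\widehat K$, and by $R(d)$, $R(a)$, $R(e)$ and $R(g)$.

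Suppose that $\Gamma$ admits a realisation $s$. The elements $R(d),R(a),R(e),R(g)$ commute with $K$, so their images under $s$ restrict to bijections $D,A,E,G$ of $F$. By Proposition \ref{trivial}, the commutators $[D,A]$, $[D,E]$, $[A,G]$ and $[E,G]$ are trivial. For $f\in\{d,a,e,g\}$, the map $s(R(f))$ is at bounded distance from $R(f)\times\id$, so $h\circ s(R(f))-f\circ h$ is bounded by Proposition \ref{radial}. In view of \eqref{onto}, this contradicts Proposition \ref{line} with $Y=F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $X=\Hy^{n+1}_\R$, and let $\Gamma\subset\QC(\Sp^n)$ be the group constructed in the previous proof. Its generators are linear maps of determinant $1$, radial maps $R(f)$, and diffeomorphisms isotopic to the identity, so they preserve orientation. A section of \eqref{ses} over $\Gamma$ would be a realisation of $\Gamma$, and there is none.
\end{proof}

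\begin{remark}
This group $\Gamma$ fixes $0$ and $\infty$, so it consists of quasiconformal homeomorphisms of $\R^n$. Hence, in contrast with \cite{Ibr}, for $n\geq2$ the quasiconformal maps of $\R^n$ cannot be extended, compatibly with composition, to quasi-isometric homeomorphisms of the half-space.
\end{remark}

\section{Construction of a realisation in the remaining cases}\label{S6}

In this section we prove Theorem \ref{thC}. For the hyperbolic plane we use the action of the homeomorphisms of the circle on its arcs. This action appears in the classification of Militon \cite{Mil}, and the following proposition is the version for the circle of the result of Ibragimov \cite{Ibr}.

\begin{proposition}\label{plane}
The group $\QI(\Hy^2_\R)$ admits a realisation.
\end{proposition}

\begin{proof}
We use the disc model. To a closed arc $I\subset\Sp^1$ with midpoint $e^{i\theta}$ and length $2\pi\ell$, where $0<\ell<1$, we associate the point $z(I)=(1-\ell)e^{i\theta}$. This is a bijection onto the punctured open disc. For a homeomorphism $f$ of $\Sp^1$, we set $s(f)(z(I))=z(f(I))$ and $s(f)(0)=0$. The map $s(f)$ is continuous at $0$ by uniform continuity of $f$, so $s$ is an action by homeomorphisms.

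Suppose that $f$ is the boundary map of a quasi-isometry $\Phi$. We show that $s(f)$ is at bounded distance from $\Phi$. This is clear on the compact set $|z|\leq1/2$.

Let $\xi\in\Sp^1$ be at angular distance at least $\varepsilon>0$ from an arc $I$ of length $2\pi\ell$. The point $\xi$ and the endpoints of $I$ cut the circle into three arcs. Each of them contains an arc of length $\varepsilon\ell$ that lies within $2\pi\ell$ of the midpoint of $I$. On the latter, the Poisson kernel $(1-|z(I)|^2)/|z(I)-\cdot\,|^2$ is at least $1/(64\ell)$. So the three arcs are seen from $z(I)$ under hyperbolic angles of at least $\varepsilon/64$. By compactness, the distance from $z(I)$ to the centre of the ideal triangle with these three vertices is bounded in terms of $\varepsilon$.

Now let $\ell\leq1/2$, and let $\xi$ be the antipode of the midpoint of $I$. Then the distances from $\xi$ to $I$ and from $f(\xi)$ to $f(I)$ have a positive lower bound that depends only on $f$. By the Morse lemma, $\Phi$ sends the centre of an ideal triangle to within a uniformly bounded distance of the centre of its image under $f$. Therefore $\Phi(z(I))$ is at uniformly bounded distance from $z(f(I))$.
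\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
If $X$ is irreducible, non-flat, and neither real nor complex hyperbolic, then every quasi-isometry of $X$ is at bounded distance from a unique isometry. This is due to Pansu \cite{Pan} in rank one and to Kleiner--Leeb \cite{KL} in higher rank. In this case $\QI(X)$ is realised by isometries.

The condition in the first statement is necessary by Theorem \ref{thB}. Suppose that it holds, and write $X=Y_1\times\dots\times Y_l$ with the $Y_k$ irreducible. After rescaling, we may suppose that homothetic factors are equal. By [\cite{KL}, Section 1.1], every quasi-isometry of $X$ is, up to bounded distance and a permutation of equal factors, a product of quasi-isometries of the factors. Thus
$$\QI(X)\cong\big(\QI(Y_1)\times\dots\times\QI(Y_l)\big)\rtimes\Sigma,$$
where $\Sigma$ is the group of these permutations. Each $\QI(Y_k)$ admits a realisation, by the first paragraph or by Proposition \ref{plane}. Using the same realisation for equal factors, and letting $\Sigma$ permute the coordinates, we obtain a realisation of $\QI(X)$.

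The second statement follows from the first paragraph and Theorem \ref{thB}, except when $X$ is the hyperbolic plane. In that case bi-Lipschitz homeomorphisms are quasiconformal, and it follows from the theorem of Epstein--Markovic \cite{EM} that \eqref{ses} does not split for $n=1$.
\end{proof}

\begin{remark}
The groups of Section \ref{S5} contain torsion, and in the complex case they contain the anti-holomorphic isometry $\kappa$. We do not know whether the subgroup in Theorem \ref{thA} can be chosen to be torsion-free.
\end{remark}

\end{document}
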